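\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}
\DontPrintSemicolon
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ot}{\widetilde{O}_{\eps}}
\newcommand{\Oh}{\widehat{O}_{\eps}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\imb}{\mathrm{im}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\key}{\mathrm{key}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\paid}{\mathrm{paid}}
\newcommand{\dropped}{\mathrm{dropped}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\src}{\mathsf{s}}
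\newcommand{\snk}{\mathsf{t}}

\title{Multi-Commodity Flows on Dense Directed Graphs:\\ Polynomially Many Commodities in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an $n^{2+o(1)}\eps^{-O(1)}$-time algorithm for $(1-\eps)$-approximate concurrent and maximum (weighted) multi-commodity flow on $n$-vertex directed graphs with up to $k=n^{0.08}$ source--sink pairs. On dense graphs and for fixed $\eps$, this is almost linear in the input. It removes the entire factor $k$ from the $m^{1+o(1)}k\eps^{-1}$ bound of [Chen--Graur--Sidford, STOC 2025]. For every $k\le n$, the running time is at most $n^{2+o(1)}k^{0.73}\eps^{-O(1)}$. The algorithm outputs the amount routed for each commodity, and can write out the flow of any one commodity within the same time bound.

Our main tool is an accelerated online flow method in which different edges are updated at different rates. Its error depends on the total update period along a flow path. Its iterates have a closed form, so their sums over all commodities can be evaluated by rectangular matrix multiplication. We combine this method with a shortest-path router that all commodities share, and with the shortcut graphs of [Bernstein--Blikstad--Li--Saranurak--Tu, FOCS 2025].
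\end{abstract}

\tableofcontents

\section{Introduction}

We study multi-commodity flow (MCF) on a directed graph $G=(V,E,u)$ with $n$ vertices, $m$ edges and capacities $u$. There are $k\le n$ commodities, and commodity $j$ has a source $s_j$ and a sink $t_j\ne s_j$. A \emph{feasible MCF with values $\beta\in\R^k_{\ge0}$} consists of an $s_j$--$t_j$ flow $f_j$ of value $\beta_j$ for each $j$, with $\sum_jf_j\le u$. There are three classical objectives.
\begin{itemize}
\item \textbf{Concurrent MCF}: given demands $D_j$, maximize $\min_j\beta_j/D_j$.
\item \textbf{Maximum MCF}: maximize $\sum_j\beta_j$.
\item \textbf{Maximum weighted MCF}: given weights $w_j$, maximize $\sum_jw_j\beta_j$.
\end{itemize}
Capacities, demands and weights are positive integers bounded by $\poly(n)$.

High-accuracy MCF is as hard as linear programming already for $k=2$ \cite{DKZ22}, so fast algorithms aim for a $(1-\eps)$-approximation. One line of work reduces the problem to about $k$ single-commodity flow computations \cite{LMP95,Rad97}. Its best bound is the $m^{1+o(1)}k\eps^{-1}$ of Chen, Graur and Sidford \cite{CGS25}. A second line augments along shortest paths and reaches about $mn\eps^{-2}$ \cite{GK07,Fle00,Kar08,Mad10}. On dense graphs, all of these bounds are at least $n^2k$, the cost of reading the graph once per commodity.

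The bound $mk$ is the size of an explicit solution. But the input has size only $m+k$, and the amounts routed are just $k$ numbers. Single-commodity flow can be solved in time almost linear in the input \cite{CKL22}. We ask whether the same is possible for polynomially many commodities.

\subsection{Our Results}

We show that it is possible on dense directed graphs. As any algorithm faster than $mk$ must, ours represents its solution implicitly. We use a form of the subset queries of \cite{HHL24}. Say that $g\in\R^E_{\ge0}$ \emph{supports $\beta$ units from $s$ to $t$} if there is an $s$--$t$ flow $f\le g$ of value $\beta$.

\begin{definition}[Implicit MCF]\label{def:implicit}
An \emph{implicit MCF} lists values $\beta_1,\dots,\beta_k$ and determines vectors $g_1,\dots,g_k\ge0$ such that $\sum_jg_j\le u$ and each $g_j$ supports $\beta_j$ units from $s_j$ to $t_j$. A \emph{query} names a set $J\subseteq[k]$ and is answered by $\sum_{j\in J}g_j$.
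\end{definition}

One query and one maximum flow computation give the explicit flow of any chosen commodity. The flows obtained in this way are jointly feasible.

Let $\omega<2.372$ \cite{ADV25} be the matrix multiplication exponent. Let $\alpha>0.321$ \cite{VXXZ24} be the largest number such that an $N\times N^\alpha$ matrix and an $N^\alpha\times N$ matrix can be multiplied in $N^{2+o(1)}$ operations. We write $\Oh(\cdot)$ to hide factors $n^{o(1)}\eps^{-O(1)}$.

\begin{theorem}[Almost-Linear Time MCF]\label{thm:main}
There is a randomized algorithm that, given a directed graph with $k\le n^{\alpha/4}$ commodities and $\eps\in(0,1)$, computes with high probability a $(1-\eps)$-approximate implicit solution to concurrent, maximum, or maximum weighted MCF. The algorithm and each query take $\Oh(n^2)$ time.
\end{theorem}

Here $\alpha/4>0.08$. The theorem is one point on a trade-off that saves a power of $k$ for every $k\le n$. Let $\MM(b,r)$ bound the time to multiply a $b\times r$ by an $r\times b$ matrix, or a $b\times b$ by a $b\times r$ matrix.

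\begin{theorem}[General Trade-off]\label{thm:tradeoff}
For every $k\le n$ and all integers $1\le h\le b\le n$, the guarantee of Theorem~\ref{thm:main} holds with running time and query time
\begin{equation}\label{eq:time}
\Oh\Big(nb^2+\frac{n^2}{b^2}\,\MM(b,kh)+\frac{n^2k}{h}\Big).
\end{equation}
In particular, it holds with time $\Oh(n^2k^{\theta})$, where $\theta=\frac{1+\omega}{7-\omega}<0.73$.
\end{theorem}

The recent bound $\omega\le9/4$ \cite{Ope26} gives $\theta\le13/19$.

\paragraph{The need for matrix multiplication.}
Take a tripartite graph with parts $A,B$ of size $n$ and a third part $[k]$. Direct its edges from $A$ to $B$. Add edges from $s_j$ to the neighbors of $j$ in $A$, and from the neighbors of $j$ in $B$ to $t_j$. The maximum MCF is positive exactly when the graph has a triangle. Triangle detection with three parts of size $n$ splits into $n/k$ such instances. So for $k=n^{\Omega(1)}$, an $n^2k^{1-\Omega(1)}$-time approximation gives truly subcubic triangle detection, which is known only by algebraic methods.

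\paragraph{Online flows with multiple update rates.}
Our optimization tool, Theorem~\ref{thm:online}, concerns a network in which link $e$ may change its flow only once every $\tau_e$ rounds. An adversary chooses link costs in $[0,1]$. Consider any path from the source to the sink. Up to a $1+O(\eps)$ factor and an error of $O(\eps)$ per round, our total cost plus our total violation of flow conservation exceeds the cost of the path by at most $\poly(\eps^{-1}\log n)$ times the sum of its periods. The only requirement is that adjacent nodes have periods within a factor of two.

\paragraph{Limitations and open problems.}
Our bounds do not improve on \cite{CGS25} for sparse graphs. Our dependence on $\eps^{-1}$ is a fixed polynomial, whereas theirs is linear. They also allow convex costs and arbitrary demand vectors. With super-terminals, our algorithm delivers all but an $\eps$ fraction of each of $k$ demand vectors, but it does not meet them exactly. It would be interesting to close these gaps. Another question is whether almost-linear time extends to $k=n^{\alpha}$, the range in which matrix multiplication solves the triangle instance above in $n^{2+o(1)}$ time.

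\subsection{Overview of Approach}

For this overview, let $G$ be acyclic, with vertices numbered $1,\dots,n$ in topological order, and ignore factors of $\eps^{-1}$ and $\log n$. The \emph{span} of an edge is the difference of its endpoints.

\paragraph{Updating long edges rarely.}
There are $O(nB)$ edges of span about $B$, and a path uses $O(n/B)$ of them. This suggests updating such edges only $n/B$ times, for $O(n^2)$ updates per scale. The same count underlies decremental shortest paths \cite{BGW20} and weighted push-relabel \cite{BBST24} on dense graphs. Those algorithms visit edges in an order that depends on the commodity. We need one schedule for all commodities, so that their updates can be batched.

We therefore use a first-order method on a fixed schedule, giving each edge a period proportional to its span. The number of rounds must be \emph{linear} in the total period of a path. Local load balancing \cite{AL94} has a quadratic dependence on path length, so we need acceleration. We use extrapolation \cite{RS13} together with a variant of Sherman's regularizer \cite{She17,JST19,JT23}, in which the step size at a node is inversely proportional to the flow through it.

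Extrapolation fails when a slow edge meets a fast node, because the edge cannot predict the node's potential over a whole period. We replace each vertex by a \emph{ladder} of copies with periods $1,2,4,\dots$, and attach each edge to the copies of its own period. Climbing and descending the ladder adds only a constant multiple of that period to a path.

\paragraph{Summing over commodities.}
Following \cite{CY24,CGS25}, we measure the use of an edge by $\sum_jf_j^{1+1/p}$ for a moderately large integer $p$. The flow of commodity $j$ on an edge $(x,y)$ then has the form
\[
K_{xy}\,(a_{jy}-a'_{jx})_+^p .
\]
The method needs only the sums of these numbers over $j$, over $x$ and over $y$. Matou\v{s}ek's technique for dominance products \cite{Mat91} computes all three on a $b\times b$ tile in $b^{2+o(1)}$ time if $k^2\le b^\alpha$.

\paragraph{Sharing the short edges.}
Short edges form tiles too small for this saving. We cut the order into blocks of $b=\sqrt n$ vertices and let a commodity jump between any two vertices of a block in one step. One router per block carries the combined jumps of all commodities and charges them prices. It uses exponential edge lengths and decremental shortest paths, as in \cite{GK07,Kar08,Mad10}. Its data structures cost $b^3$ per block, or $n^2$ overall, independently of $k$. The prices may change abruptly, which is why our online method allows adversarial costs.

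\paragraph{General graphs.}
The argument needs only an order in which flow paths cross each position a few times. The shortcut graphs of \cite{BBL25} provide one. We need their guarantees for multi-commodity flows, so we include a construction and proof.

\subsection{Related Work}

\paragraph{MCFs.}
Kolmogorov \cite{Kol26} surveys approximation algorithms for MCF and gives a new reduction from maximum MCF to about $k\eps^{-2}$ minimum cost flows. For undirected graphs, Sherman \cite{She17} obtains $mk\eps^{-1}$ up to logarithmic factors. Almost-linear time in $m+k$ is known there for larger approximation factors \cite{HHL24}. High-accuracy algorithms use fast matrix multiplication to solve linear systems, and take more than $n^2k$ time on dense graphs \cite{BZ23}.

\paragraph{Flows on dense directed graphs.}
Vertex orders derived from expander hierarchies give combinatorial $n^{2+o(1)}$-time algorithms for maximum flow \cite{BBST24,BBL25}. Related reductions to acyclic graphs do the same for minimum cost flow \cite{HJS26}. These algorithms handle one commodity.

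\paragraph{Methods with several rates.}
Gradient sliding \cite{Lan16} queries different terms of an objective at different frequencies. Our method has the same aim. It treats logarithmically many rates at once and measures violations in $\ell_1$.

\subsection{Paper Organization}
Section~\ref{sec:online} develops the online method. Section~\ref{sec:share} gives the two subroutines that share work between commodities. Section~\ref{sec:mcf} combines them and proves Theorems~\ref{thm:main} and~\ref{thm:tradeoff}. Appendix~\ref{app:shortcut} constructs the shortcut graph.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.}
We write $z_+=\max(z,0)$, and $\Ot(\cdot)$ hides factors $\poly(\eps^{-1}\log n)$. We assume $\eps\ge1/\poly(n)$, since otherwise linear programming meets our bounds. The internal accuracy $\gamma=\Theta(\eps)$ is at most $1/768$.

Running times count arithmetic operations, comparisons and roundings on real numbers. We do not give a finite-precision analysis. The speed-up does not come from packing data into long numbers: all computed values have magnitude at most $2^{\Ot(1)}$.

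\paragraph{Cited algorithms.}
We use fast matrix multiplication and one other algorithm. A minimum cost maximum flow with polynomially bounded integer data can be computed deterministically in $m^{1+o(1)}$ time \cite{CKL22,BCK23}. The two shapes in the definition of $\MM$ have the same exponent, so $\MM(b,r)=b^{2+o(1)}$ for $r\le b^\alpha$. Splitting into square products gives $\MM(b,r)\le b^{o(1)}(b^2r^{\omega-2}+b^{\omega-1}r)$.

\paragraph{Ordered graphs.}
An \emph{ordered graph} is a simple directed graph with vertices $1,\dots,n$. An edge $e=(x,y)$ has $\spn(e)=|x-y|$, and it \emph{crosses} the gaps between consecutive vertices from $x$ to $y$. A path has \emph{width at most $W$} if it crosses every gap at most $W$ times. All paths are simple.

\begin{theorem}[Shortcut Graph, after \cite{BBL25}]\label{thm:shortcut}
In $\Oh(n^2)$ time one can compute an ordered graph $H\supseteq G$ with $O(n\log n)$ vertices and capacities $u_H\in[1/\poly(n),\poly(n)]$, and a nonnegative linear map $\Pi:\R^{E(H)}\to\R^{E}$ that can be applied in $\Ot(n^2)$ time. With high probability the following hold.
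\begin{enumerate}
\item Every MCF in $G$ with loads at most $\nu u$ can be rerouted in $H$, with the same values and loads at most $\nu u_H$, along paths of width at most $W=\Ot(1)$.
\item $\Pi u_H\le(1+\gamma)u$. If $g$ supports $\beta$ units from $s\in V$ to $t\in V$ in $H$, then $\Pi g$ does so in $G$.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:shortcut}.

\section{Online Flows with Multiple Update Rates}\label{sec:online}

Consider a directed network with link set $\cE$, two terminals $\src$ and $\snk$, and no loops or isolated nodes. Each node $x$ has a \emph{period} $\tau_x$, which is a power of two. The periods of adjacent nodes differ by a factor of at most two. A link $e=(x,y)$ has period $\tau_e=\max(\tau_x,\tau_y)$.

There are rounds $t=0,\dots,T-1$, where $T$ is a multiple of every period. The \emph{epochs} of a node or link of period $\tau$ are the intervals $[i\tau,(i+1)\tau)$. At the start of each of its epochs, link $e$ chooses a flow $f_e\ge0$ and then learns a cost $c_e\in[0,1]$. Both stay fixed during the epoch. Costs may depend on all flows chosen so far. The \emph{imbalance} at $x$ is
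\[
\imb_x(f)=\sum_{e\text{ leaving }x}f_e-\sum_{e\text{ entering }x}f_e-[x=\src]+[x=\snk].
\]
It vanishes at every node exactly when $f$ is a unit $\src$--$\snk$ flow. Set
\[
p=\lceil\gamma^{-1}\ln(3|\cE|/\gamma)\rceil,\qquad\Lambda=p/\gamma,\qquad f_0=2^{-p},\qquad\zeta=(1-\gamma)^p.
\]
Then $f_0\le\zeta\le\gamma/(3|\cE|)$.

\begin{algorithm}[h]
\caption{Online flow with multiple update rates}\label{alg:online}
$Y_x,\phi_x,\Phi_x\gets0$ for all nodes $x$, and $C_e\gets\Lambda\tau_e$ for all links $e$\;
\For{$t=0,\dots,T-1$}{
\ForEach{link $e=(x,y)$ with $\tau_e\mid t$}{
$\hat Z_e\gets(\Phi_y+\tau_e\phi_y-\tau_y\phi_y^2/2)-(\Phi_x+\tau_e\phi_x+\tau_x\phi_x^2/2)$\;
$f_e\gets((\hat Z_e)_+/C_e)^p$\;
}
Receive the costs $c_e$ of these links and set $C_e\gets C_e+\tau_ec_e$\;
\ForEach{node $x$ with $\tau_x\mid t$}{
$Y_x\gets Y_x+\tau_x\imb_x(f)$ and $M_x\gets\tau_x\sum_{e\ni x}(f_e+f_0)$\;
$\phi_x\gets$ the point of $[-1,1]$ nearest to $Y_x/M_x$, and $\Phi_x\gets\Phi_x+\tau_x\phi_x$\;
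}
}
\end{algorithm}

We write $f(t),c(t),\phi(t),M(t)$ for the values at the end of round $t$. The links at a node keep their flows throughout each epoch of that node. Hence the final value of $Y_x$ is $\sum_t\imb_x(f(t))$.

\begin{theorem}\label{thm:online}
For every cost sequence and every unit $\src$--$\snk$ flow $f^\star\in[0,1]^{\cE}$, Algorithm~\ref{alg:online} ends with
\[
\sum_x|Y_x|+(1-8\gamma)\sum_t\langle c(t),f(t)\rangle\le\sum_t\langle c(t),f^\star\rangle+(\Lambda+1)\sum_e\tau_ef_e^\star+\gamma T.
\]
\end{theorem}

The proof has a node part and a link part. Each change of a potential $\phi_x$ contributes a negative term at the node, and this term pays for the prediction errors it causes on the links.

For the analysis, put $\phi_x(-1)=0$, let $\phi_x(T)$ be the sign of the final $Y_x$, and let $\delta_x(t)=\phi_x(t)-\phi_x(t-1)$. For $e=(x,y)$ and $0\le t\le T$ define
\begin{align*}
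Z_e(t)&=\sum_{0\le s<t}(\phi_y(s)-\phi_x(s))-\tfrac12\tau_x\phi_x(t)^2-\tfrac12\tau_y\phi_y(t)^2,\\
R_e&=\sum_{t=1}^Tf_e(t-1)\big(Z_e(t)-Z_e(t-1)\big),\qquad
\mathcal D=\sum_x\sum_{t=1}^TM_x(t-1)\,\delta_x(t)^2 .
\end{align*}

\subsection{The Nodes}

\begin{lemma}\label{lem:node}
$\sum_x|Y_x|\le\sum_e\big(f_e^\star Z_e(T)-R_e+\tau_ef_e^\star+\tau_ef_0\big)-\mathcal D/2$.
\end{lemma}

\begin{proof}
Fix a node. Let $Y_i,M_i,\phi_i$ be its values in epoch $i=1,\dots,I$, with $Y_0=0$ and $\phi_{I+1}=\mathrm{sign}(Y_I)$. Summation by parts gives
\[
|Y_I|=\sum_{i=1}^I(Y_i-Y_{i-1})\phi_i+\sum_{i=1}^IY_i(\phi_{i+1}-\phi_i).
\]
Since $\phi_i$ is the projection of $Y_i/M_i$ onto $[-1,1]$,
\[
Y_i(\phi_{i+1}-\phi_i)\le M_i\phi_i(\phi_{i+1}-\phi_i)=\tfrac12M_i(\phi_{i+1}^2-\phi_i^2)-\tfrac12M_i(\phi_{i+1}-\phi_i)^2 .
\]
Summing over epochs and nodes, we get
\[
\sum_x|Y_x|\le\sum_x\sum_{t<T}\phi_x(t)\imb_x(f(t))+\frac12\sum_x\sum_{t=1}^TM_x(t-1)\big(\phi_x(t)^2-\phi_x(t-1)^2\big)-\frac{\mathcal D}{2}.
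\]
Because $\imb(f^\star)=0$, we have $\sum_x\phi_x\imb_x(f)=\sum_{e=(x,y)}(f^\star_e-f_e)(\phi_y-\phi_x)$. Substitute this and the definition of $M_x$, and collect the terms of each link $e$. The terms containing $f_e$ sum to $-R_e$. Those containing $f^\star_e$ sum to at most $f_e^\star(Z_e(T)+\tau_e)$. Those containing $f_0$ telescope to at most $\tau_ef_0$.
\end{proof}

\subsection{The Links}

We use the following stability property of $p$-th powers.

\begin{fact}\label{fact:stable}
If $r,r'\ge0$ and $r'\le r+\frac1{4p}$, then $(r')^p+f_0\le2(r^p+f_0)$. Also $r^{p-1}\le2(r^p+f_0)$.
\end{fact}

\begin{proof}
If $r'\le1/2$, then $(r')^p\le f_0$. Otherwise $r\ge(1-\frac1{2p})r'$, so $r^p\ge(r')^p/2$. For the second claim, $r^{p-1}\le2r^p$ if $r\ge1/2$, and $r^{p-1}\le2f_0$ otherwise.
\end{proof}

Consider an epoch $[t,t+\tau)$ of a link $e=(x,y)$, where $\tau=\tau_e$. At its start, the algorithm holds $\Phi_x=\sum_{0\le s<t}\phi_x(s)$ and $\phi_x=\phi_x(t-1)$, and likewise for $y$. So the prediction $\hat Z=\hat Z_e$ is the value that $Z^+=Z_e(t+\tau)$ would have if both potentials stayed at their values from round $t-1$. It follows that
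\begin{equation}\label{eq:pred}
|Z^+-\hat Z|\le5\tau\qquad\text{and}\qquad|Z^+-\hat Z|\le2\tau\sum_{v\in\{x,y\}}\sum_{s=t}^{t+\tau}|\delta_v(s)| .
\end{equation}
Define the \emph{error} of the epoch as $2\gamma\tau^{-1}(f_e(t)+f_0)(Z^+-\hat Z)^2$. Let $\err_e$ be the sum of the errors of all epochs of $e$.

\begin{lemma}\label{lem:link}
For every link $e$,
\[
f_e^\star Z_e(T)-R_e+(1-8\gamma)\sum_tc_e(t)f_e(t)\le f_e^\star\Big(\Lambda\tau_e+\sum_tc_e(t)\Big)+\zeta T+\err_e .
\]
\end{lemma}

\begin{proof}
Use the potential $\Psi(Z,C)=Z_+^{p+1}/((p+1)C^p)$, which is convex in $Z$. Fix an epoch as above, with flow $f$ and cost $c$, and put $Z^-=Z_e(t)$. Let $C$ and $C^+=C+\tau c=(1+\xi)C$ be the values of $C_e$ before and after its update. As $C\ge\Lambda\tau$, we have $p\xi\le\gamma c$. We move from $(Z^-,C)$ to $(Z^+,C^+)$ in three steps.

First, $f=\partial_Z\Psi(\hat Z,C)$, so convexity gives
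\[
\Psi(\hat Z,C)-\Psi(Z^-,C)\le f\,(\hat Z-Z^-).
\]

Second, $\Psi(\hat Z,C)=Cf^{1+1/p}/(p+1)$ and $1-(1+\xi)^{-p}\ge(1-\gamma)p\xi$. Also $p/(p+1)\ge1-\gamma$. Considering $f\ge\zeta$ and $f<\zeta$ separately shows that $f^{1+1/p}\ge(1-\gamma)f-\zeta$. Therefore
\[
\Psi(\hat Z,C^+)-\Psi(\hat Z,C)\le-(1-\gamma)^2\tau cf^{1+1/p}\le-(1-3\gamma)\tau cf+\tau\zeta .
\]

Third, $\partial_Z\Psi(\hat Z,C^+)=(1+\xi)^{-p}f$ differs from $f$ by at most $\gamma cf$. For $Z$ between $\hat Z$ and $Z^+$, \eqref{eq:pred} gives $Z_+/C^+\le\hat Z_+/C+5/\Lambda$. By Fact~\ref{fact:stable},
\[
\partial_Z^2\Psi(Z,C^+)=\frac{p\,(Z_+/C^+)^{p-1}}{C^+}\le\frac{4p(f+f_0)}{\Lambda\tau}=\frac{4\gamma(f+f_0)}{\tau}.
\]
Taylor's theorem and \eqref{eq:pred} now give
\[
\Psi(Z^+,C^+)-\Psi(\hat Z,C^+)\le f\,(Z^+-\hat Z)+5\gamma\tau cf+\frac{2\gamma(f+f_0)}{\tau}(Z^+-\hat Z)^2 .
\]

Add the three inequalities and sum over epochs. The initial potential is zero because $Z_e(0)\le0$. With the final value $C_e=\Lambda\tau_e+\sum_tc_e(t)$, we obtain
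\[
\Psi(Z_e(T),C_e)\le R_e-(1-8\gamma)\sum_tc_e(t)f_e(t)+\zeta T+\err_e .
\]
Finally, Young's inequality and $f_e^\star\le1$ give $\Psi(Z,C)\ge Zf_e^\star-\frac p{p+1}C(f_e^\star)^{1+1/p}\ge(Z-C)f_e^\star$.
\end{proof}

The next lemma is where we use that adjacent periods are comparable.

\begin{lemma}\label{lem:err}
$\sum_e\err_e\le\mathcal D/2+\sum_e\tau_ef_0$.
\end{lemma}

\begin{proof}
In the first epoch of $e$ the flow is zero, so the error is at most $50\gamma\tau_ef_0\le\tau_ef_0$.

Consider a later epoch $[t,t+\tau_e)$. Since the previous epoch, $\hat Z_e$ has changed by at most $7\tau_e$, and $C_e$ has not decreased. As $7/\Lambda\le1/(4p)$, Fact~\ref{fact:stable} gives
\[
f_e(t)+f_0\le2(f_e(s-1)+f_0)\qquad\text{for }t\le s\le t+\tau_e .
\]
Each endpoint $v$ has $\tau_e\le2\tau_v$, so the double sum in \eqref{eq:pred} has at most six nonzero terms. By Cauchy--Schwarz, the error of the epoch is at most
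\[
48\gamma\tau_e(f_e(t)+f_0)\sum_{v,s}\delta_v(s)^2\le192\gamma\sum_{v\in e}\sum_{s=t}^{t+\tau_e}\tau_v(f_e(s-1)+f_0)\,\delta_v(s)^2 .
\]
Each $s$ appears for at most two epochs of $e$. Summing over epochs and links gives at most $384\gamma\mathcal D\le\mathcal D/2$.
\end{proof}

\subsection{Putting It All Together}

\begin{proof}[Proof of Theorem~\ref{thm:online}]
Add Lemma~\ref{lem:node}, Lemma~\ref{lem:link} for every link, and Lemma~\ref{lem:err}. The terms $f^\star_eZ_e(T)$, $R_e$, $\err_e$ and $\mathcal D$ cancel. The remaining additive error is $\sum_e(\zeta T+2\tau_ef_0)\le3\zeta T|\cE|\le\gamma T$.
\end{proof}

\section{Sharing Work Between Commodities}\label{sec:share}

This section gives the two subroutines used to simulate Algorithm~\ref{alg:online} for all commodities at once. The first adds up their flows. The second routes the totals and supplies the costs.

\subsection{Summing Flows by Matrix Multiplication}

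\begin{lemma}\label{lem:tile}
Let $a,a'\in\R^{k\times b}$ and $K\in\R^{b\times b}$, and put $F_{jxy}=K_{xy}(a_{jy}-a'_{jx})_+^p$ for an integer $p=\Ot(1)$. For any $1\le h\le b$, all sums $\sum_jF_{jxy}$, $\sum_xF_{jxy}$ and $\sum_yF_{jxy}$ can be computed in $\Ot(\MM(b,kh)+kb^2/h)$ time.
\end{lemma}

\begin{proof}
We follow \cite{Mat91}. For each $j$, sort the $2b$ numbers $a_{jy},a'_{jx}$ and cut the list into $h$ consecutive buckets of size $O(b/h)$. There are $O(kb^2/h)$ triples $(j,x,y)$ whose two numbers share a bucket. We evaluate these directly.

In any other triple, $F_{jxy}=K_{xy}(a_{jy}-a'_{jx})^p$ if $a_{jy}$ lies in the later bucket, and $F_{jxy}=0$ otherwise. For $r=0,\dots,p$ define $b\times kh$ matrices
\[
U^{(r)}_{x,(j,i)}=\tbinom pr(-a'_{jx})^{p-r}\,[a'_{jx}\text{ is in bucket }i],\qquad
V^{(r)}_{y,(j,i)}=a_{jy}^r\,[a_{jy}\text{ is in a bucket after }i].
\]
The expression $K_{xy}\sum_{r,i}U^{(r)}_{x,(j,i)}V^{(r)}_{y,(j,i)}$ equals $F_{jxy}$ on these triples, and is zero on triples that share a bucket. Its sums over $j$, $x$ and $y$ are obtained in $O(b^2+bkh)$ time per $r$ from the products $U^{(r)}(V^{(r)})^\top$, $K^\top U^{(r)}$ and $KV^{(r)}$, respectively.
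\end{proof}

\subsection{A Shared Router}\label{sec:router}

Fix an ordered graph with capacities $u$, and a width bound $W=\Ot(1)$. Let $n$ and $b\le n$ be powers of two, and put $L=\log_2(n/b)$. Fix also a set of $\Ot(1)$ \emph{rates} $\sigma$. Capacities and rates lie in $[1/\poly(n),\poly(n)]$.

For $0\le i\le L$, cut the order into \emph{level-$i$ blocks} of $2^ib$ consecutive vertices. A \emph{level-$0$ connection} is an ordered pair of distinct vertices in one level-$0$ block. For $i\ge1$, a \emph{level-$i$ connection} is an edge between the two halves of a level-$i$ block.

Time consists of $N$ \emph{phases} of $S$ rounds each, so $T=NS$. Here $S\ge n/b$ is a power of two, and $N=\lceil c_0\gamma^{-2}\ln n\rceil$ for a sufficiently large constant $c_0$. Each edge has a load, which is initially zero and only increases. Define lengths and a discount factor by
\[
\ell_e=\frac1{u_e}(1+\gamma)^{\lfloor\load_e/(Su_e)\rfloor},\qquad\rho(t)=\frac{\gamma}{n^2}(1+\gamma)^{-\lfloor t/S\rfloor}.
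\]
Write $\ell(t)$ for the lengths at the end of round $t$.

Every connection has a \emph{quote}. If the quote is finite, the connection also has a \emph{quoted path} between its ends, of length at most the quote. At level $i\ge1$, the path is the edge itself and the quote is its length. At level $0$, quotes come from the following lemma.

\begin{lemma}\label{lem:quotes}
Suppose each length increases $\Ot(1)$ times and stays within $2^{\pm\Ot(1)}$. In $\Ot(b^3)$ total time, one can deterministically maintain nondecreasing quotes for all connections of a level-$0$ block, such that:
\begin{enumerate}
\item the quote of $(x,y)$ is at most $(1+\gamma)\ell(P)$ for every $x$--$y$ path $P$ of width at most $W$ inside the block;
\item the quoted paths from each $x$ lie in $\Ot(1)$ trees rooted at $x$ inside the block.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Even--Shiloach trees \cite{ES81} with the lazy scanning of \cite{BGW20}. Fix a root $x$ and a unit $\eta$, which is a power of two. Keep integer labels on the block, initially zero. An edge $e=(v,w)$ has
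\[
\key(e)=\spn(e)\lceil\lab(v)/\spn(e)\rceil+\lceil\ell_e/\eta\rceil .
\]
Thus $\lab(v)+\ell_e/\eta\le\key(e)\le\lab(v)+\ell_e/\eta+\spn(e)$. While some $w\ne x$ has a label smaller than all keys entering it, increment that label. Replace a label by $\infty$ when it exceeds $3Wb/\gamma$.

When no increment applies, each $w\ne x$ with a finite label has an entering edge of key at most $\lab(w)$. Labels strictly increase along these edges, so they form a tree rooted at $x$. The tree path to $w$ has length at most $\eta\,\lab(w)$.

We also have an invariant: $\lab(w)\le\ell(P)/\eta+\spn(P)$ for every $x$--$w$ path $P$ for which the right side is at most $3Wb/\gamma$. Here $\spn(P)$ is the sum of the spans on $P$. Length increases preserve the invariant. So do increments, because the new label is at most the key of the last edge of $P$.

Run this structure for all $\Ot(1)$ units in the relevant range, and quote $\min_\eta\eta\,\lab(y)$. A path $P$ as in item 1 has $\spn(P)\le Wb$. Choose $\eta$ with $\gamma\ell(P)/2<\eta Wb\le\gamma\ell(P)$. The invariant then gives $\eta\,\lab(y)\le(1+\gamma)\ell(P)$.

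For the time bound, keep the keys entering each vertex in a heap. When a label rises from $z$ to $z+1$, only outgoing edges whose span divides $z$ change their keys. We find them from precomputed divisor lists. A vertex has at most two outgoing edges of each span $s$, and each changes its key $\Ot(b/s)$ times. Hence each root and unit cost $\Ot(b^2)$ in total.
\end{proof}

\paragraph{Requests.}
In each round $t$ divisible by $2^i$, every level-$i$ connection receives one \emph{request} for each rate $\sigma$. The current \emph{price} of a request is $\min(1,\sigma\rho(t)\cdot\text{quote})$. While the price is below $1$, the router serves the request along the quoted path. Serving an amount $z$ adds $\sigma z$ to the load of every edge on the path. If the price reaches $1$, the rest of the request is \emph{dropped}. The \emph{final price} is the price at the end of the round.

Requests with the same rate and first vertex inside a level-$0$ block are served together, as in \cite{Kar08}. A \emph{step} first drops those of price $1$. It then serves the largest common fraction of the others for which no $\load_e$ passes its next multiple of $Su_e$. Lengths and quotes are updated between steps. Requests on higher levels are served in the same way, one at a time.

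Let $\dropped$ be the total amount dropped. Let $\paid$ be the sum, over all load increments, of the increment times the current value of $\rho\,\ell_e$.

\begin{lemma}\label{lem:router}
The router takes $\Ot(nb^2+Tnb)$ time and satisfies:
\begin{enumerate}
\item $\load_e\le(1+\gamma)Tu_e$ for every edge $e$;
\item the sum over requests of size times final price is at least $\paid+\dropped$;
\item $\sum_t\rho(t)\langle u,\ell(t)\rangle\le(1+\gamma)\,\paid+\gamma T$.
\end{enumerate}
\end{lemma}

\begin{proof}
An edge receives load only while $\sigma\rho(t)\ell_e<1$ for some rate $\sigma$. At such a time, $\lfloor\load_e/(Su_e)\rfloor\le N+O(\gamma^{-1}\log n)$. By the choice of $c_0$, this is at most $(1+\gamma)N-1$. This proves item 1, and also the hypotheses of Lemma~\ref{lem:quotes}.

Serving an amount $z$ adds at most $z$ times the current price to $\paid$. Prices do not decrease within a round, and a request that is partly dropped has final price $1$. This proves item 2.

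For item 3, the initial values $u_e\ell_e=1$ contribute at most $\gamma T$. Suppose the exponent of $e$ rises from $r$ to $r+1$ in a phase with discount $\rho$. This adds $\gamma(1+\gamma)^r$ to $u_e\ell_e$. The discounts from the start of that phase onward sum to at most $S\rho(1+\gamma)/\gamma$. So the rise contributes at most $(1+\gamma)^{r+1}S\rho$. It was caused by $Su_e$ units of load, placed at length $(1+\gamma)^r/u_e$ and discount at least $\rho$. These units contributed at least $(1+\gamma)^rS\rho$ to $\paid$.

A step in a level-$0$ block takes $\Ot(b)$ time, by summing requests up the trees. It either finishes its group of requests or increases a length. So a block has $\Ot(Tb+b^2)$ steps. The $n/b$ blocks, including their quotes, cost $\Ot(Tnb+nb^2)$. Level $i\ge1$ has at most $2^inb$ connections. Each has $\Ot(T/2^i)$ requests and $\Ot(1)$ length increases.
\end{proof}

\section{Directed Multi-Commodity Flows}\label{sec:mcf}

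We first solve a feasibility problem on ordered graphs, and then derive the main theorems from it.

\subsection{Algorithm for Ordered Graphs}

\begin{theorem}\label{thm:ordered}
Consider an ordered graph and a bound $W=\Ot(1)$. Suppose commodity $j$ has a rate $\sigma_j$, there are $\Ot(1)$ distinct rates, and rates and capacities lie in $[1/\poly(n),\poly(n)]$. A deterministic algorithm computes an implicit MCF with values $\beta$, with running time and query time \eqref{eq:time}, that has the following guarantee.

If some MCF along paths of width at most $W$ has loads at most $(1-10\gamma)u$ and values $\beta^\star$ with $\sum_j\beta^\star_j/\sigma_j=1$, then $\sum_j\beta_j/\sigma_j\ge1-5\gamma$.
\end{theorem}

\paragraph{The network.}
Round $b$ up to a power of two, and pad the graph with isolated vertices so that $n\ge b$ is a power of two. Use the connections of Section~\ref{sec:router}. The network has a node $(j,v,i)$ of period $2^i$ for every commodity $j$, vertex $v$ and level $0\le i\le L$. We call the nodes with first coordinate $j$ \emph{copy $j$}. The terminals $\src,\snk$ have period $1$. There are three kinds of links:
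\begin{itemize}
\item a \emph{connection link} $(j,x,i)\to(j,y,i)$ for each level-$i$ connection $(x,y)$;
\item \emph{ladder links} in both directions between $(j,v,i)$ and $(j,v,i+1)$;
\item \emph{terminal links} $\src\to(j,s_j,0)$ and $(j,t_j,0)\to\snk$.
\end{itemize}
Adjacent nodes have periods within a factor of two, as required. The connection links are never listed explicitly.

\paragraph{The algorithm.}
Put $\bar\tau=(5L+4)Wn/b$. Let $S\ge n/b$ be the least power of two for which $T=NS\ge(\Lambda+1)\bar\tau/\gamma$. Then $T=\Ot(n/b)$. We run Algorithm~\ref{alg:online} for $T$ rounds, with costs chosen as follows.

Ladder and terminal links have cost zero. At the start of an epoch of a level-$i$ connection, for each rate $\sigma$, we add the flows on its links in all copies $j$ with $\sigma_j=\sigma$. We submit $2^i$ times this sum as a request. Its final price becomes the cost of each of these links for the epoch.

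Each commodity owns its proportional share of a request, of the loads that the request creates, and of the amount dropped. Let $\load^{(j)}$ and $\dropped_j$ be the total shares of commodity $j$. Let $I_j$ be the flow on the link $\src\to(j,s_j,0)$, summed over all rounds. The output is
\[
g_j=\frac{\load^{(j)}}{(1+\gamma)T},\qquad
\beta_j=\frac{\sigma_j}{(1+\gamma)T}\Big(I_j-\sum_{x\in\text{copy }j}|Y_x|-\dropped_j\Big)_+ .
\]

\begin{proof}[Proof of Theorem~\ref{thm:ordered}]
\emph{Feasibility.} Lemma~\ref{lem:router} gives $\sum_jg_j\le u$. Let $\bar f=\sum_tf(t)$. Take any set $A$ of nodes in copy $j$ that contains $(j,s_j,0)$ but not $(j,t_j,0)$. The net outflow of $\bar f$ from $A$ to the rest of the copy is $I_j+\sum_{x\in A}Y_x$.

Remove the dropped amounts from $\bar f$. Then every such cut still has capacity at least $I_j-\sum_{x\in\text{copy }j}|Y_x|-\dropped_j$. By the max-flow min-cut theorem, what remains supports this many units from $(j,s_j,0)$ to $(j,t_j,0)$. Contract the ladders, and replace each connection by the paths along which it was served. This multiplies amounts by $\sigma_j$, and shows that $g_j$ supports $\beta_j$ units.

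\emph{A comparison flow.} Let $P$ be an $s_j$--$t_j$ path of width at most $W$. For $i\ge1$, each level-$i$ connection crosses the middle gap of its block. So $P$ contains at most $Wn/(2^ib)$ of them. Removing all these edges leaves at most $Wn/b+1$ subpaths, each inside a level-$0$ block.

We lift $P$ to an $\src$--$\snk$ walk through copy $j$. Each nontrivial subpath becomes one level-$0$ connection link. For a level-$i$ edge, the walk climbs the ladder, takes the connection link, and descends. These links have total period at most $5\cdot2^i$. The walk uses no link twice, and its total period is at most
\[
5LWn/b+(Wn/b+1)+2\le\bar\tau .
\]

Lift every path of the assumed MCF, dividing the amounts of commodity $j$ by $\sigma_j$. This gives a unit flow $f^\star\in[0,1]^{\cE}$ with $\sum_e\tau_ef_e^\star\le\bar\tau$. The discount is constant on each epoch and lengths only increase. So by Lemma~\ref{lem:quotes}, the lift of $P$ costs at most $(1+\gamma)\sigma_j\rho(t)\sum_{e\in P}\ell_e(t)$ in round $t$. Item 3 of Lemma~\ref{lem:router} then gives
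\[
\sum_t\langle c(t),f^\star\rangle\le(1+\gamma)(1-10\gamma)\sum_t\rho(t)\langle u,\ell(t)\rangle\le(1-8\gamma)\,\paid+\gamma T .
\]

\emph{Value.} Item 2 of Lemma~\ref{lem:router} says that $\sum_t\langle c(t),f(t)\rangle\ge\paid+\dropped$. Insert both estimates in Theorem~\ref{thm:online}. The terms in $\paid$ cancel, leaving
\[
\sum_x|Y_x|+(1-8\gamma)\,\dropped\le\gamma T+(\Lambda+1)\bar\tau+\gamma T\le3\gamma T .
\]
Thus $\sum_x|Y_x|+\dropped\le4\gamma T$. Since $\sum_jI_j=T+Y_{\src}$, we conclude that
\[
\sum_j\frac{\beta_j}{\sigma_j}\ge\frac{1-4\gamma}{1+\gamma}\ge1-5\gamma .
\]

\emph{Running time.} Nodes, ladder links and terminal links are updated explicitly. This takes $\Ot(Tnk)=\Ot(n^2k/h)$ time, as $h\le b$.

Now fix a level $i$ and a rate. The links of one connection in the copies of this rate have always had the same costs, so they share one value $C_{xy}$. By Algorithm~\ref{alg:online}, their flows are $K_{xy}(a_{jy}-a'_{jx})_+^p$. Here $K_{xy}=C_{xy}^{-p}$, or $K_{xy}=0$ if $(x,y)$ is not a level-$i$ connection. The arrays $a,a'$ are computed from the node variables.

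The level-$i$ connections lie in $2^in/b$ tiles of size $b\times b$. On each tile, Lemma~\ref{lem:tile} gives the request sizes and the inflows and outflows of the nodes. With the node degrees, these are all that the node updates need. A second call, with each $K_{xy}$ multiplied by the fraction dropped, gives the increments of $\dropped_j$.

Level $i$ has $T/2^i$ epochs. So over all levels and rates there are $\Ot(Tn/b)=\Ot(n^2/b^2)$ calls to Lemma~\ref{lem:tile}. The router takes $\Ot(nb^2+n^2)$ time. The total is within \eqref{eq:time}.

\emph{Queries.} To answer a query $J$, repeat the deterministic computation. One extra call to Lemma~\ref{lem:tile} per tile, rate and epoch, restricted to $J$, gives the share of $J$ in every request. In each router step, sum these shares along the same trees. This produces $\sum_{j\in J}g_j$.
\end{proof}

\subsection{Application: Maximum and Concurrent MCF}

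\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
\emph{Maximum (weighted) MCF.} Build $H$ by Theorem~\ref{thm:shortcut}. Round the weights down to powers of $1+\gamma$, and let $\mathrm{OPT}$ be the optimum in $G$ for the rounded weights. It is either zero or at least $1$. For each power $F$ of $1+\gamma$ between $1/2$ and $\max_jw_j\sum_eu_e$, apply Theorem~\ref{thm:ordered} to $H$ with $\sigma_j=F/w_j$. Keep the output of largest value.

If $\mathrm{OPT}>0$, some guess satisfies $F\le(1-10\gamma)\mathrm{OPT}\le(1+\gamma)F$. Scale an optimal flow to value $F$ and reroute it in $H$ by Theorem~\ref{thm:shortcut}. The result meets the hypothesis of Theorem~\ref{thm:ordered}, so the output has value at least $(1-5\gamma)F$. The vectors $\Pi g_j/(1+\gamma)$, with values $\beta_j/(1+\gamma)$, form an implicit MCF in $G$. Its value is at least $1-O(\gamma)$ times the original optimum. Queries are answered by linearity of $\Pi$.

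\emph{Concurrent MCF.} Put $D=\sum_jD_j$. The optimum $\lambda^\star$ is either zero or in $[1/D,\sum_eu_e]$. We test values $\lambda>0$ that are multiples of $1/\lceil D/\eps\rceil$.

Give each commodity a new source, joined to $s_j$ by an edge of capacity $\lambda D_j$, and scale capacities to integers. Start with $w_j=1$, and repeat the following $R=\lceil\eps^{-1}\log_2(2D)\rceil$ times. Solve maximum weighted MCF to accuracy $\eps^2$. If the value is below $(1-\eps^2)\lambda\sum_jw_jD_j$, reject $\lambda$. This happens only if $\lambda>\lambda^\star$. Otherwise, double $w_j$ for every $j$ with $\beta_j<(1-\eps)\lambda D_j$.

Since $\beta_j\le\lambda D_j$ for all $j$, the doubled commodities carry at most an $\eps$ fraction of $\sum_jw_jD_j$. So this sum never exceeds $(1+\eps)^RD\le2^{3\eps R}=\poly(n)$, and each weight is doubled at most $3\eps R$ times. If $\lambda$ is not rejected, the average of the $R$ solutions therefore routes at least $(1-4\eps)\lambda D_j$ for every $j$.

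Binary search finds a value $\lambda$ that is accepted or zero, and whose successor is rejected. Then $\lambda\ge(1-\eps)\lambda^\star$. Rescaling $\eps$ completes the proof of \eqref{eq:time}.

\emph{The exponent $\theta$.} Take $b=\lceil(nk^\theta)^{1/2}\rceil$ and $h=\lceil k^{1-\theta}\rceil$. Then $h\le b\le n$, because $3/5\le\theta\le1$. The first and third terms of \eqref{eq:time} are $O(n^2k^\theta)$. The second is
\[
\Oh\big(n^2(kh)^{\omega-2}+n^2kh\,b^{\omega-3}\big).
\]
We have $(2-\theta)(\omega-2)\le\theta$, which is equivalent to $(\omega-3)^2\ge0$. Also $b\ge k^{(1+\theta)/2}$ and $2-\theta-(3-\omega)(1+\theta)/2=\theta$. So both parts are $\Oh(n^2k^\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $b=\lceil\sqrt n\rceil$ and $h=k$ in Theorem~\ref{thm:tradeoff}. Then $kh\le n^{\alpha/2}\le b^\alpha$, so $\MM(b,kh)=b^{2+o(1)}$. All three terms of \eqref{eq:time} are $\Oh(n^2)$.
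\end{proof}

\appendix
\section{Constructing the Shortcut Graph}\label{app:shortcut}

The hierarchy, the stars and the vertex order below are those of \cite{BBL25}, and the rerouting idea goes back to \cite{BBST24}. The decomposition uses the cut-matching game \cite{KRV09} in its directed form \cite{Lou10}, with the fake edges of \cite{CGL20}.

\subsection{One Level of the Hierarchy}

\begin{lemma}\label{lem:decomp}
Let $X\subseteq E$ be nonempty, and let $d(v)$ be the total capacity of the edges of $X$ leaving $v$. In $n^{2+o(1)}$ time one can compute a set $X'\subseteq E$ with $u(X')\le u(X)/2$, and a set of \emph{good} vertices that contains the tail of every edge of $X\setminus X'$. Each good vertex $v$ has vectors $A_v,B_v\in\R^E_{\ge0}$, and any linear combination of these vectors can be computed in $\Ot(n^2)$ time. Moreover:
\begin{enumerate}
\item $\sum_vd(v)(A_v+B_v)\le Qu$, for a fixed $Q=\poly(\log n)$;
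\item with high probability, whenever good vertices $v,v'$ lie in one strongly connected component of $G-X'$, the vector $A_v+B_{v'}$ supports one unit from $v$ to $v'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R=\lceil c_1\ln^2n\rceil$ for a large constant $c_1$. Let $\delta=1/(64R)$ and $\kappa=2\lceil\delta^{-1}\ln u(E)\rceil+2$. We process vertex sets $C$ recursively, starting from $V$. A set with $d(C)=0$ is final. On any other set we play at most $R$ rounds of the following game.

\emph{The game.} We build Markov matrices $P_1,P_2,\dots$ on $\{v\in C:d(v)>0\}$, each with stationary distribution $\mu=d/d(C)$. After $r$ rounds, let $\xi(v)$ be row $v$ of $P_r\cdots P_1$, minus $\mu$. To play a round, draw a uniform sign vector $z$ and compute $x(v)=\langle\xi(v),z\rangle$. Split $d$ on $C$ as $d^-+d^+$ at a weighted median $x_0$. Each part has mass $d(C)/2$, with $x\le x_0$ on the support of $d^-$ and $x\ge x_0$ on that of $d^+$.

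In $G[C]$ with capacities $\kappa u$, compute a maximum flow with supplies $d^-$ and demands $d^+$, and another with the roles exchanged. Using unit costs makes both flows acyclic.

Suppose one of them has value below $(1/2-\delta)d(C)$. Its minimum cut splits $C$ into a source side and a sink side, each of weight more than $\delta d(C)$. The edges from the first side to the second have capacity at most $d(C)/(2\kappa)$. Add these edges to $X'$, abandon the game, and recurse on both sides.

Otherwise, follow each flow at random, choosing at every vertex in proportion to the flow. This couples the supply that it uses with the demand that it meets. Couple the remaining supply and demand independently, and call those pairs \emph{fake}. Let $\Gamma$ be the sum of the two completed couplings. Both its marginals are $d$, and its fake mass is at most $2\delta d(C)$. The next Markov matrix is
\[
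P(v,v')=\tfrac12[v=v']+\frac{\Gamma(v,v')}{2d(v)}.
\]
If all $R$ rounds succeed, then $C$ is final.

Each split reduces the weight by a factor $1-\delta$, so at most $\kappa/2$ levels of the recursion make cuts. These cuts have total capacity at most $u(X)/4$. Each strongly connected component of $G-X'$ lies in a final set. Applying $P$ or its transpose takes one pass over two acyclic flows. The sets at each depth are disjoint, so the total time is $n^{2+o(1)}$.

\emph{Mixing.} For the analysis, let an abandoned game continue with arbitrary couplings of $d^-$ and $d^+$. Put $\Xi=\sum_vd(v)\|\xi(v)\|_2^2$, which is initially at most $2d(C)$. By Jensen's inequality, a round decreases $\Xi$ by at least $\frac14\sum\Gamma(v,v')\|\xi(v)-\xi(v')\|_2^2$.

Coupled vertices lie on opposite sides of $x_0$, and $\sum_vd(v)x(v)=0$. Hence
\[
\sum\Gamma(v,v')(x(v)-x(v'))^2\ge2\sum_vd(v)(x(v)-x_0)^2\ge2\sum_vd(v)x(v)^2 .
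\]
The sum $\sum_vd(v)x(v)^2$ has expectation $\Xi$ and is always at most $n\Xi$. By Hoeffding's inequality, with probability at least $1-1/(2n)$, all pairs satisfy
\[
(x(v)-x(v'))^2\le10\ln n\,\|\xi(v)-\xi(v')\|_2^2 .
\]
So the expected decrease is at least $\Xi/(40\ln n)$. With high probability, $\Xi$ is below any prescribed inverse polynomial after $R$ rounds. As $d$ is integral and polynomially bounded, every entry $(v,w)$ of $P_R\cdots P_1$ is then at least $\frac78\mu(w)$.

\emph{The vectors.} In a final set of positive weight, consider the walk that starts from $\mu$ and uses $P_R,\dots,P_1$ in turn. Each real move follows the corresponding flow through $G[C]$. The walk makes a fake move with probability at most $R\delta$.

Call $v$ good if $d(v)>0$ and this probability is at most $1/8$, both given that the walk starts at $v$ and given that it ends at $v$. By Markov's inequality, the other vertices have weight at most $16R\delta\,d(C)=d(C)/4$. Add their outgoing edges in $X$ to $X'$. Now $u(X')\le u(X)/2$.

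Let $A_v$ be twice the expected edge-use vector of the walk, given that it starts at $v$. Define $B_v$ in the same way, given that it ends at $v$. The probabilities above, and linear combinations of these vectors, are computed by $O(R)$ forward or backward passes over the flows. Each stationary step uses at most $\kappa u/d(C)$ in expectation. Since the final sets are disjoint, item 1 holds with $Q=4R\kappa$.

For item 2, take good $v,v'$ in the same final set. The last vertex of the walk from $v$ has distribution at least $\frac78\mu$ pointwise. By Bayes' rule, so does the first vertex of the walk to $v'$. Discarding walks with fake moves removes mass at most $1/8$ from each distribution. The remaining parts overlap in mass at least $5/8$. Joining walks on this overlap shows that $(A_v+B_{v'})/2$ supports at least $1/2$ unit from $v$ to $v'$.
\end{proof}

\subsection{Putting It All Together}

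\begin{proof}[Proof of Theorem~\ref{thm:shortcut}]
Start with $X_1=E$, and let $X_{i+1}$ be the set that Lemma~\ref{lem:decomp} returns for $X_i$. Then $X_{q+1}=\emptyset$ for some $q=O(\log n)$. The \emph{rank} of an edge is the largest $i$ with $e\in X_i$. A \emph{rank-$i$ component} is a strongly connected component of the graph of edges of rank at most $i$. It lies in one strongly connected component of $G-X_{i+1}$.

For a rank-$i$ component $C$, let $E_{i,C}$ be the set of rank-$i$ edges with both ends in $C$. The tails of these edges are good at stage $i$.

\emph{Stars.} Put $K=\lceil qQ/\gamma\rceil$. For each nonempty $E_{i,C}$, add a center $r$. For each tail $v$ of an edge of $E_{i,C}$, add the edges $(v,r)$ and $(r,v)$. Each has capacity $1/K$ times the total capacity of the edges of $E_{i,C}$ leaving $v$. This defines $H$.

Let $\Pi$ fix the edges of $G$. Let it send the unit vectors of $(v,r)$ and $(r,v)$ to the stage-$i$ vectors $A_v$ and $B_v$. Then $\Pi u_H\le(1+qQ/K)u\le(1+\gamma)u$. Any flow path passing $v\to r\to v'$ can use $A_v+B_{v'}$ instead. This proves item 2.

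\emph{The order.} Sort the rank-$q$ components topologically. Inside each rank-$(i+1)$ component, sort the rank-$i$ components topologically with respect to the edges of rank at most $i$. Order each rank-$1$ component arbitrarily. Insert each center between the first two vertices of its component.

An edge of $G$ that belongs to no $E_{i,C}$ points forward. To see this, take the largest rank at which its ends lie in different components, which is at least its own rank. Hence an edge that crosses a gap backward belongs to $E_{i,C}$, or to its star, for a component $C$ with vertices on both sides of the gap. There is at most one such component of each rank.

\emph{Rerouting.} Decompose the MCF into paths, and process the sets $E_{i,C}$ one at a time. Suppose a path uses the edges $e_1,\dots,e_z$ of the current set in this order, with $z>2K$. Split its flow into $K$ equal parts. Part $a$ follows the path to the tail of $e_a$, passes through the center to the tail of $e_{z+1-a}$, and then follows the rest of the path.

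Each new path is simple and uses fewer than $2K$ edges of the set. No other edge gains load, except in the current star. The load on $(v,r)$ or $(r,v)$ is at most $1/K$ times the previous load on the edges of $E_{i,C}$ leaving $v$. So all loads remain at most $\nu u_H$.

At the end, each path uses at most $2K$ edges of each set and at most two edges of each star. It therefore crosses any gap backward at most $q(2K+2)$ times. Its width is at most $W=2q(2K+2)+1=\Ot(1)$.
\end{proof}

\end{document}
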